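\documentclass[11pt]{amsart}
\usepackage[a4paper,text={147mm,230mm},centering]{geometry}
\usepackage{amsmath,amssymb,mathtools,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmx}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\val}{\mathfrak{v}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\Lu}{\Lambda^{\mathrm{univ}}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cone}{Cone}
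\numberwithin{equation}{section}

\begin{document}
\title[Non-displaceable fibers with vanishing Floer cohomology]{On non-displaceable Gelfand--Zeitlin fibers with vanishing Floer cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Grassmannian $\Gr(2,n)$ has a segment of non-displaceable Gelfand--Zeitlin fibers for each divisor $1<r<n$ of $n$, and that every non-displaceable fiber lies over the convex hull of the center and these segments. When $n$ is a product of at least three primes, a continuum of these fibers are tori whose Floer cohomology vanishes for all coefficients, local systems and bulk deformations. Hence Floer cohomology does not classify the non-displaceable Gelfand--Zeitlin fibers.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Since the work of Floer \cite{Floer}, the standard way to show that no Hamiltonian isotopy moves a Lagrangian submanifold off itself has been to find a version of its Floer cohomology that does not vanish. This paper shows that for the Gelfand--Zeitlin fibers of flag manifolds this method cannot give a complete answer, and supplies a method that goes further.

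\begin{definition}
A compact subset $L$ of a symplectic manifold is \emph{displaceable} if some Hamiltonian diffeomorphism maps $L$ into its complement. Otherwise it is \emph{non-displaceable}.
\end{definition}

For a Lagrangian torus, one looks for a critical point of the disk potential function, possibly after a bulk deformation by ambient cycles \cite{ChoOh,FOOO}. A natural test of this strategy is the Gelfand--Zeitlin (GZ) system on a partial flag manifold \cite{GS}. Its image is a polytope. The interior fibers are Lagrangian tori, whose potential was computed by Nishinou--Nohara--Ueda \cite{NNU}, and some boundary fibers are Lagrangians that are not tori \cite{CKO1}. The following is \cite[Question 1.2]{Kim}.

\begin{question}\label{question_main}
Which fibers of a Gelfand--Zeitlin system, tori or not, are non-displaceable?
\end{question}

The central torus is non-displaceable by \cite{NNU}, and certain fibers $\mathrm{U}(k)\subset\Gr(k,2k)$ are by \cite{NU,EL}. Cho--Kim--Oh \cite{CKO2} proposed as candidates the segments from the center of the polytope to the monotone non-torus fibers. Using bulk deformations, they showed that several such segments in complete flag manifolds consist of non-displaceable fibers. Together with \cite{Pabiniak}, this settles the case of flags in $\C^3$. Kim \cite{Kim} found a segment in $\mathcal{F}\ell(1,n;n+1)$, and singled out Grassmannians as the hardest case because they have only one divisor class to deform by. In the other direction, the Lagrangian non-torus fibers of $\Gr(2,p)$ are displaceable when $p$ is prime \cite{CKO1}.

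In this article we treat $\Gr(2,n)$ for every $n\ge4$. Each divisor $r>1$ of $n$ determines a point $\bu_r$ of the polytope, see~\eqref{equ_ur}. The point $\bu_n$ is the center, and the fiber over any other $\bu_r$ is a monotone non-torus Lagrangian. Let $L_r(s)$ be the fiber over $(1-s)\bu_n+s\bu_r$. It is a Lagrangian torus for $0\le s<1$.

\begin{thmx}[Theorems~\ref{theorem_segments}, \ref{theorem_vanishing}, \ref{theorem_displace} and~\ref{theorem_flags}]\leavevmode
\begin{enumerate}
\item If $n=rm$ with $r,m\ge2$, then $L_r(s)$ is non-displaceable for all $0\le s\le1$.
\item Suppose that $m$ is composite or is a proper divisor of $r$. For $0<s<1$, the Floer complex of $L_r(s)$ with universal local coefficients over $\Z$ is contractible. For small $s>0$, every bulk-deformed Floer cohomology of $L_r(s)$ vanishes as well.
\item Every non-displaceable fiber of $\Gr(2,n)$ lies over the convex hull of points $\bu_{r_1},\dots,\bu_{r_k}$ with $r_1\mid r_2\mid\cdots\mid r_k=n$.
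\item Let $n$ be a product of at least three primes. Every flag manifold $\mathcal{F}\ell(n_1,\dots,n_k;n)$ with some $n_i=2$, including the complete one, has a Kirillov--Kostant--Souriau form for which a continuum of GZ tori are non-displaceable and have contractible Floer complex.
\end{enumerate}
\end{thmx}

Parts (1) and (3) decide every segment of Cho--Kim--Oh type in $\Gr(2,n)$. They answer Question~\ref{question_main} for $\Gr(2,n)$ when $n$ is a prime or a product of two primes. Part (2) shows that for every other $n$, beginning with $\Gr(2,8)$, the answer is not given by Floer cohomology. Tonkonog--Vianna \cite{TV} studied tori in $\C P^2$ whose Floer cohomology over the Novikov field vanishes, and Sun \cite{Sun} recently proved them non-displaceable using $2$-adic coefficients. For the tori in (2), no change of coefficients helps. Mak--Smith \cite{MS} found non-displaceable Lagrangian links with displaceable components, whereas our examples are connected.

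The proof of (1) keeps more of the Floer complex than its homotopy type. With two independent local systems $y,y'$, the Floer complex of a torus is a matrix factorization of $W(y)-W(y')$, where $W$ is the potential. The $K$-theory class of its cokernel is not a homotopy invariant. Modulo vector bundles on the ambient space, however, it is preserved by homotopy equivalences of small energy, and hence by Hamiltonian isotopies. For a displaceable torus this forces the class of the diagonal to vanish. The resulting criterion, Theorem~\ref{theorem_criterion}, asks for a pair of cycles that intersect like the two thimbles of a critical point, and does not need the critical point itself. For $L_r(s)$ the cycles come from critical points of the Marsh--Rietsch mirror \cite{MR} that lie outside the torus chart. Such points were realized by immersed Lagrangians in \cite{HKL}.

\begin{remark}
Matrix factorizations from Lagrangian tori appear in \cite{CHL}. Our invariant is in the spirit of Floer-theoretic Whitehead torsion \cite{AK} and of the decomposition of the diagonal \cite{BS}. The proof of (3) uses the diffeomorphism of Alekseev--Meinrenken \cite{AM}, its tropical limit \cite{ALL}, and hyperbolic polygons as in \cite{KMT}.
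\end{remark}

We do not obtain a full classification when $n$ is a product of three or more primes, since the points allowed by (3) but not covered by (1) remain undecided. Nor do we determine whether the tori in (2) are stably displaceable.

\section{Preliminaries}

This section fixes notation and collects the facts from Floer theory that we use.

\subsection{Gelfand--Zeitlin systems}

For $\lambda=(\lambda_1\ge\dots\ge\lambda_n)$, let $\mathcal{O}_\lambda\subset\mathfrak{u}(n)^*$ be the manifold of Hermitian matrices with spectrum $\lambda$, with its Kirillov--Kostant--Souriau form. Write $x^{(j)}$ for the leading $j\times j$ block of $x$, and $u_1^{(j)}\ge\dots\ge u_j^{(j)}$ for its eigenvalues. These functions form the GZ system $\Phi_\lambda$. Its image is the polytope $\Delta_\lambda$ defined by
\begin{equation}\label{equ_interlace}
u_i^{(n)}=\lambda_i,\qquad u_i^{(j+1)}\ge u_i^{(j)}\ge u_{i+1}^{(j+1)}.
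\end{equation}
A diffeomorphism that displaces a fiber also displaces the nearby ones, so the points of $\Delta_\lambda$ with non-displaceable fiber form a closed set.

For $\Gr(2,n)$ we take $\lambda=(n,n,0,\dots,0)$ and put $a_j=u_1^{(j)}$, $b_j=u_2^{(j)}$ and $b_1=0$. All other entries vanish, and $a_{n-1}=n$. The facets of $\Delta_\lambda$ are given by
\begin{equation}\label{equ_facets}
a_{j+1}\ge a_j\ge b_{j+1}\ge b_j\qquad(1\le j\le n-2).
\end{equation}

\subsection{The potential function}

\begin{definition}
A Lagrangian torus $L$ in a closed symplectic manifold $(M,\omega)$ is \emph{admissible} if there is a compatible complex structure $J$ such that $(M,J)$ is Fano, every non-constant holomorphic disk on $L$ has Maslov index at least two, and those of index two are regular. It is \emph{rational} if $\omega(\pi_2(M,L))\subset\frac1q\Z$ for some positive integer $q$.
\end{definition}

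Let $N=\dim L$, and fix a spin structure and a basis of $H_1(L;\Z)$. The \emph{potential function} is
$$
W(y)=\sum_{\mu(\beta)=2}n_\beta\,T^{\omega(\beta)}y^{\partial\beta},\qquad y=(y_1,\dots,y_N),
$$
where $n_\beta$ counts the disks in class $\beta$ through a generic point of $L$. We write $\val$ for the valuation with $\val(T)=1$. For rational $L$ we put $t=T^{1/q}$, and we replace $q$ by a multiple whenever convenient.

\begin{theorem}[{\cite[Sections 9 and 10]{NNU}, see also \cite[Section 2.1]{CKO2}}]\label{theorem_NNU}
The fiber over an interior point of $\Delta_\lambda$ is admissible. Attach a variable $y_i^{(j)}$ to each non-constant entry $u_i^{(j)}$, and put $y_i^{(j)}=1$ for the constant ones. For a suitable normalization of $\omega$ and spin structure, $W$ is the sum of the monomials
$$
T^{\,u_i^{(j)}-u_k^{(l)}}\,y_i^{(j)}/y_k^{(l)}
$$
over the facets $u_i^{(j)}\ge u_k^{(l)}$ of $\Delta_\lambda$.
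\end{theorem}

The fiber is rational when $\lambda$ and the point are rational. For $\Gr(2,n)$ we pass to the variables $P_j,E_j$ defined by
$$
T^{a_j}y_1^{(j)}=T^{j+1}E_j/P_j,\qquad T^{b_j}y_2^{(j)}=T^{j-1}P_j\qquad(1\le j\le n-1),
$$
where $y_2^{(1)}=1$. Thus $P_1=1$ and $E_{n-1}=P_{n-1}$. Then $W=T\cdot W_0$, where
\begin{equation}\label{equ_W0}
W_0=\sum_{j=1}^{n-2}(e_j+f_j+g_j),\qquad
e_j=\frac{E_{j+1}P_j}{E_jP_{j+1}},\quad f_j=\frac{P_{j+1}}{P_j},\quad g_j=\frac{E_j}{P_jP_{j+1}}.
\end{equation}
We also set $e_0=f_{n-1}=0$.

\subsection{The universal Floer complex}

Let $L$ be admissible. Let $\Lu$ be the ring of series $\sum c_iT^{\mu_i}$ with $c_i\in\Z[y^{\pm1},y'^{\pm1}]$ and $\mu_i\to\infty$, where $y'$ is a second copy of the variables $y$. For a generic Hamiltonian $H\colon[0,1]\times M\to\R$, let $CF(H)$ be the $\Z/2$-graded free $\Lu$-module on the chords of $H$ from $L$ to $L$.

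Connect each chord $p$ to a fixed constant path, within the space of paths from $L$ to $L$. This gives $p$ an action $\mathcal{A}(p)$. It also closes up each Floer strip $u$ to an annulus, with area $\omega(u)\in\omega(\pi_2(M,L))$ and boundary classes $\partial_0u,\partial_1u\in H_1(L;\Z)$. The odd operator $d$ counts rigid strips with weights $\pm T^{\omega(u)}y^{\partial_0u}y'^{\partial_1u}$. We call $(CF(H),d)$ the \emph{universal Floer complex}. We put
$$
\val\Big(\sum c_p\,p\Big)=\min_p\big(\val(c_p)+\mathcal{A}(p)\big),\qquad \val(\phi)=\inf_{c\ne0}\big(\val(\phi c)-\val(c)\big)
$$
for a chain and a linear map respectively, with the sign of $\mathcal{A}$ chosen so that $\val(d)\ge0$. Let $S=\C[y^{\pm1},y'^{\pm1}]$. For rational $L$, all maps below have entries in $S((t))$.

\begin{proposition}\label{proposition_Floer}
Put $F=W(y)-W(y')$.
\begin{enumerate}
\item We have $d^2=F\cdot\mathrm{id}$.
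\item If $|H-H'|\le\epsilon$, there are even maps $\phi\colon CF(H)\to CF(H')$ and $\psi\colon CF(H')\to CF(H)$ commuting with $d$, and odd maps $h,h'$ with
$$
1-\psi\phi=dh+hd,\qquad 1-\phi\psi=dh'+h'd.
$$
They satisfy $\val(\phi),\val(\psi)\ge-\epsilon$ and $\val(h),\val(h')\ge-2\epsilon$.
\item Let $L$ be rational. Let $H$ be $C^2$-small and equal near $L$ to the pull-back of a Morse function on $L$, and connect its chords through constant paths. Then $d$ has entries in $S[[t]]$. On the free $S[[t]]$-module $C$ generated by the chords, there is an even map $\varepsilon\colon C\to S[[t]]/(y-y')$ with $\varepsilon d=0$. Modulo $t$, the complex $C$ is $\Z$-graded, and $\varepsilon$ makes it a finite free resolution of $S/(y-y')$.
\end{enumerate}
\end{proposition}

\begin{proof}
These are the standard constructions of \cite{Floer,Oh1,Oh2,Albers}, see also \cite{CHL}. We recall why they apply. Use almost complex structures that are close to $J$ and equal to $J$ along the boundary of the domain. They are tamed by a K\"ahler form representing $c_1(M)$. So every sphere or disk bubble lowers the index by at least two, exactly as in the monotone case. In moduli spaces of dimension at most one, the only bubbles are therefore disks of index two on constant strips, and these give (1), up to an overall sign that plays no role. Part (2) is the usual energy estimate for continuation maps and their homotopies.

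In (3), the map $\varepsilon$ counts rigid disks with one boundary puncture, as in the Piunikhin--Salamon--Schwarz (PSS) map. The boundary of such a disk is connected, so its weight is defined once $y=y'$. The one-dimensional moduli spaces degenerate only by breaking off a strip, whence $\varepsilon d=0$. A strip or punctured disk with $\omega(u)\le0$ has small energy. It therefore stays in a Weinstein neighborhood of $L$ and has $\omega(u)=0$, see \cite{Oh2}. Modulo $t$ we thus obtain the Floer complex of the zero section of $T^*L$ with its PSS map. It computes the homology of $L$ in the local system $S$ with holonomy $y/y'$. Since $L$ is a torus, this homology is $S/(y-y')$, in degree zero.
\end{proof}

The complex is \emph{contractible} if $dh+hd=1$ for some $h$. The Floer complex of $L$ with local systems of any rank over any ring is obtained from $CF(H)$ by extension of scalars. So is the complex with unitary local systems over a complete non-Archimedean field, such as a Novikov field or a $p$-adic field. Contractibility therefore implies that all these Floer cohomology groups vanish.

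\section{Main results}

We now state the results precisely. All the relevant points of the polytope of $\Gr(2,n)$ have the form
\begin{equation}\label{equ_depth}
a_j=j+1-s_j,\qquad b_j=j-1+s_j\qquad(1\le j\le n),
\end{equation}
where $s_1=s_{n-1}=0$ and $s_n=1$. For a divisor $r>1$ of $n$, let $\bu_r$ be the point with
\begin{equation}\label{equ_ur}
s_j=\begin{cases}1&\text{if }r\mid j,\\0&\text{otherwise.}\end{cases}
\end{equation}
Let $n=rm$ with $r,m\ge2$. The fiber $L_r(s)=\Phi_\lambda^{-1}\big((1-s)\bu_n+s\bu_r\big)$ has $s_j=s$ for $j=r,2r,\dots,n-r$, and $s_j=0$ for the other $j<n$. By~\eqref{equ_facets}, it is an interior fiber when $0\le s<1$.

\begin{theorem}\label{theorem_segments}
The fiber $L_r(s)$ is non-displaceable for every $0\le s\le1$.
\end{theorem}

For the next theorem we impose the condition
\begin{equation}\label{equ_condition}
m\text{ is composite, or }m\text{ is a proper divisor of }r.
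\end{equation}
Such a factorization exists exactly when $n$ is a product of at least three primes, not necessarily distinct.

\begin{theorem}\label{theorem_vanishing}
Assume~\eqref{equ_condition}.
\begin{enumerate}
\item For $0<s<1$, the universal Floer complex of $L_r(s)$ is contractible.
\item Let $\Lambda$ be the Novikov field over $\C$ and $\Lambda_0$ its valuation ring. For all sufficiently small $s>0$, we have $HF\big((L_r(s),\mathfrak{b},b);\Lambda\big)=0$ for every $\mathfrak{b}\in H^{\mathrm{even}}(\Gr(2,n);\Lambda_0)$ and every weak bounding cochain $b$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{theorem_displace}
If the fiber of $\Gr(2,n)$ over $\bu$ is non-displaceable, then $\bu$ is a convex combination of points $\bu_{r_1},\dots,\bu_{r_k}$ with $1<r_1\mid r_2\mid\cdots\mid r_k=n$.
\end{theorem}

By \cite{CKO1,ChoKim}, the monotone Lagrangian fibers of $\Gr(2,n)$ lie over the points~\eqref{equ_depth} of $\Delta_\lambda$ with all $s_j\in\{0,1\}$. Theorems~\ref{theorem_segments} and~\ref{theorem_displace}, with the non-displaceability of the central fiber, give the following.

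\begin{corollary}\leavevmode
\begin{enumerate}
\item Consider the segment from $\bu_n$ to the position $\bu$ of a monotone non-torus fiber. If $\bu$ is one of the points $\bu_r$, every fiber over the segment is non-displaceable. Otherwise only the central one is.
\item If $n$ is a prime or a product of two primes, the non-displaceable fibers of $\Gr(2,n)$ are exactly the central fiber and the fibers $L_r(s)$.
\end{enumerate}
\end{corollary}

\begin{example}
In $\Gr(2,8)$, the $12$-dimensional tori with
$$
(s_1,\dots,s_7)=(0,s,0,s,0,s,0)\quad\text{or}\quad(0,0,0,s,0,0,0),\qquad 0<s<1,
$$
are non-displaceable, and their universal Floer complexes are contractible.
\end{example}

\begin{theorem}\label{theorem_flags}
Let $n$ be a product of at least three primes, and let $2\in\{n_1,\dots,n_k\}$. There is an orbit $\mathcal{O}_\lambda\simeq\mathcal{F}\ell(n_1,\dots,n_k;n)$ and a segment in the interior of $\Delta_\lambda$ over which every fiber is non-displaceable and has contractible universal Floer complex.
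\end{theorem}

Section~\ref{section_diagonal} develops the obstruction to displacement. Section~\ref{section_tori} proves Theorems~\ref{theorem_segments}, \ref{theorem_vanishing} and~\ref{theorem_flags}, and Section~\ref{section_displace} proves Theorem~\ref{theorem_displace}.

\section{Diagonal classes of potential functions}\label{section_diagonal}

Here we prove a criterion for non-displaceability that applies to potentials without critical points. Let $X=(\C^*)^k\times\C^{N-k}$, with coordinates $x=(x_1,\dots,x_N)$ and ring of regular functions $R$. Let $V\in R$ be non-constant.

\begin{definition}
The open set
$$
\Omega=\{(x,x')\in X\times X\mid\operatorname{Re}V(x)>\operatorname{Re}V(x')\}
$$
misses the diagonal. The \emph{diagonal class} $\delta(V)\in H^{2N}(X\times X,\Omega;\C)$ is the restriction of the Thom class of the diagonal.
\end{definition}

Thus $\delta(V)\ne0$ if and only if some $2N$-chain with boundary in $\Omega$ has non-zero intersection number with the diagonal. The product of the ascending and descending disks of a non-degenerate critical point is such a chain.

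\begin{definition}\label{def_leading}
We call $V$ a \emph{leading part} of a Laurent polynomial $W(y)$ over $\C((t))$ if there are units $\gamma_1,\dots,\gamma_N$ of $R[[t]]$ such that
\begin{enumerate}
\item each $x_i$ is a Laurent polynomial in $\gamma_1,\dots,\gamma_N$ over $\C((t))$, and
\item $W(\gamma)=c_0+c_1\,(V+O(t))$ for some $c_0,c_1\in\C((t))$ with $c_1\ne0$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{theorem_criterion}
Let $L$ be a rational admissible torus. If its potential function has a leading part $V$ with $\delta(V)\ne0$, then $L$ is non-displaceable.
\end{theorem}

Fix $V$ and $\gamma$, and let $R'=\C[X\times X]$ and $B=R'((t))$. The substitution $y=\gamma(x)$, $y'=\gamma(x')$ is a homomorphism $S((t))\to B$ that does not decrease valuations. We keep the name $F$ for the image of $W(y)-W(y')$. Then $\val(F)>0$, and $F=c_1\widetilde F$, where $\widetilde F\in R'[[t]]$ reduces modulo $t$ to $\overline F=V(x)-V(x')\ne0$.

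\begin{lemma}\label{lemma_cl}
There is a function $\cl$ on finitely generated $B/F$-modules, with values in $H^{2N}(X\times X,\Omega;\C)$, that is additive on short exact sequences and satisfies
\begin{enumerate}
\item $\cl(P/FP)=0$ for every finitely generated projective $B$-module $P$,
\item $\cl\big(B/(x-x')\big)=\delta(V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G_0$ denote the Grothendieck group of finitely generated modules, and let $A=R'[[t]]/\widetilde F$, so that $A[t^{-1}]=B/F$. The homomorphism
$$
G_0(A)\to G_0(R'/\overline F),\qquad [Q]\mapsto[Q/tQ]-[\ker(t\colon Q\to Q)],
$$
kills the modules annihilated by $t$. By the localization sequence it factors through a map $\mathrm{sp}\colon G_0(B/F)\to G_0(R'/\overline F)$.

A finitely generated $R'/\overline F$-module has a finite resolution by vector bundles on $X\times X$, which is exact where $\overline F\ne0$. Its local Chern character \cite[Chapter I]{BFM} lies in $H^*(X\times X,\{\overline F\ne0\};\C)$ and is additive. Define $\cl$ by applying $\mathrm{sp}$, taking the degree $2N$ part of the local Chern character, and restricting to the pair $(X\times X,\Omega)$. The lowest term of the local Chern character of the structure sheaf of a submanifold is its Thom class. This gives (2).

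For (1), choose a finitely generated $R'[[t]]$-submodule $P_0$ that spans $P$, and put $Q=P_0/tP_0$. Both $t$ and $\widetilde F$ act injectively on $P_0$. Computing the Koszul homology of $(t,\widetilde F)$ on $P_0$ in two ways, we see that $\mathrm{sp}[P/FP]$ is the class of the complex $\overline F\colon Q\to Q$. Its local Chern character is the product of $\mathrm{ch}(Q)$ and that of $\overline F\colon R'\to R'$. The latter is pulled back by $\overline F$ from $H^2(\C,\C^*)$. It vanishes on $(X\times X,\Omega)$, because $\overline F$ maps this pair into the acyclic pair $(\C,\{\operatorname{Re}>0\})$.
\end{proof}

A \emph{matrix factorization} is a finitely generated free $B$-module $C=C_0\oplus C_1$ with an odd operator $d$ such that $d^2=F$. We define
$$
\kappa(C)=\cl\big(\coker(d\colon C_1\to C_0)\big).
$$
Since $d$ is injective, the snake lemma shows that $\kappa$ is additive on short exact sequences. The module $C_0/FC_0$ is an extension of the cokernels of the two components of $d$, so the shift $C[1]$ has $\kappa(C[1])=-\kappa(C)$. Hence a morphism $\phi\colon C\to C'$ satisfies
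\begin{equation}\label{equ_cone}
\kappa(\Cone\phi)=\kappa(C')-\kappa(C).
\end{equation}
A contractible factorization may have $\kappa\ne0$. The key point is that this cannot happen if the contraction is small. To measure size, we give the elements of a basis of $C$ real weights and define $\val$ as for $CF(H)$.

\begin{lemma}\label{lemma_small}
If $dh+hd=1$ for an odd map $h$ with $2\val(h)+\val(F)>0$, then $\kappa(C)=0$.
\end{lemma}

\begin{proof}
We have $dh^2=h-hdh=h^2d$. The endomorphism $\pi=dh$ of $C_0$ satisfies $\pi^2=d(1-dh)h=\pi-Fh^2$, that is, $(2\pi-1)^2=1-4Fh^2$. Since $\val(Fh^2)>0$, the binomial series in
$$
\Pi=\tfrac12+\tfrac12(2\pi-1)(1-4Fh^2)^{-1/2}
$$
converges. It defines an idempotent $\Pi$ with $\Pi\equiv\pi$ modulo $F$. As $\pi=dh$ and $\pi d=d-Fh$, the maps $\pi$ and $d$ have the same image in $C_0/FC_0$. So the cokernel of $d$ is $P/FP$ for the projective module $P=(1-\Pi)C_0$, and Lemma~\ref{lemma_cl}(1) applies.
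\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem_criterion}]
Let $\kappa(H)$ be the value of $\kappa$ on the Floer complex of $H$ with coefficients in $B$. If $H$ displaces $L$, there are no chords and $\kappa(H)=0$. So it suffices to show that $\kappa(H)=\delta(V)$ for every generic $H$.

\emph{Step 1. The class $\kappa(H)$ does not depend on $H$.} Fix $\epsilon>0$ with $10\epsilon<\val(F)$. Any two generic Hamiltonians are joined by a finite sequence of generic ones in which neighbors differ by at most $\epsilon$. So we may assume $|H-H'|\le\epsilon$ and use the maps of Proposition~\ref{proposition_Floer}(2). On $\Cone\phi$, with differential $D$, we have
$$
D=\begin{pmatrix}-d&0\\ \phi&d\end{pmatrix},\quad
G=\begin{pmatrix}-h&\psi\\0&h'\end{pmatrix},\quad
U\coloneqq DG+GD=\begin{pmatrix}1&0\\h'\phi-\phi h&1\end{pmatrix}.
$$
Since $D^2$ is a scalar, $U$ commutes with $D$. Thus $U^{-1}G$ is a contraction of valuation at least $-5\epsilon$. Lemma~\ref{lemma_small} and~\eqref{equ_cone} give $\kappa(H)=\kappa(H')$.

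\emph{Step 2. Comparison with a Koszul factorization.} Let $H$, $C$ and $\varepsilon$ be as in Proposition~\ref{proposition_Floer}(3), and work over $S[[t]]$. Write $W(y)-W(y')=\sum(y_i-y_i')F_i$ with $F_i\in tS[[t]]$. Let $K$ be the exterior algebra on generators $\vartheta_1,\dots,\vartheta_N$, with the operator
$$
\sum_i(y_i-y'_i)\,\frac{\partial}{\partial\vartheta_i}+\sum_iF_i\,\vartheta_i\wedge{}.
$$
Let $K'$ be the kernel of the augmentation $K\to S[[t]]/(y-y')$. Modulo $t$, it is a bounded acyclic complex.

The curvatures cancel in $\Hom(C,K')$, which is therefore a complex. It is $t$-adically complete, has no $t$-torsion, and is acyclic modulo $t$. Hence it is acyclic, and so $\varepsilon$ lifts to a morphism $\phi\colon C\to K$. Modulo $t$, this is a homotopy equivalence of free resolutions. The same reasoning now shows that the endomorphism complex of $\Cone\phi$ is acyclic. Thus $\Cone\phi$ has a contraction with entries in $S[[t]]$. Lemma~\ref{lemma_small}, with all weights zero, gives $\kappa(H)=\kappa(K\otimes B)$.

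\emph{Step 3. The class of the Koszul factorization.} By Definition~\ref{def_leading}(1), the $N$ elements $\gamma_i(x)-\gamma_i(x')$ generate the ideal $(x-x')$ of $B$. This ideal has grade $N$, so their Koszul complex resolves $B/(x-x')$. By \cite[Section 7]{Eisenbud}, the module $B/(x-x')$ then has a free resolution over $B/F$ with terms $\bigwedge^i\oplus\bigwedge^{i-2}\oplus\cdots$, which agrees with $K\otimes B/F$ in degrees $i\ge N$. So the cokernel defining $\kappa(K\otimes B)$ is an even syzygy of $B/(x-x')$. Lemma~\ref{lemma_cl} gives $\kappa(K\otimes B)=\delta(V)$.
\end{proof}

We shall apply the criterion to two functions. Let $m\ge2$ and $\eta\in(\C^*)^{m-1}$, with $\eta_0=\eta_m=0$. Let $z$ range over the torus $\{z\in(\C^*)^m\mid z_1\cdots z_m=-1\}$, and let $w$ range over an affine space of any dimension. Put
\begin{align}
V_1(\eta,w)&=\sum_{l=1}^{m}(\eta_l-\eta_{l-1})^2+\sum_iw_i^2,\label{equ_V1}\\
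V_2(\eta,z,w)&=\sum_{l=1}^{m-1}\eta_l\,(z_l-z_{l+1})+\sum_iw_i^2.\label{equ_V2}
\end{align}
Neither has a critical point, since one would have to lie at $\eta=0$.

\begin{proposition}\label{proposition_models}
The classes $\delta(V_1)$ and $\delta(V_2)$ are non-zero.
\end{proposition}

\begin{proof}
The form $V_1$ is positive definite on $\R^N$. Let $\mathbf{1}=(1,\dots,1)$, and map $\R^N\times\R^N$ to $X\times X$ by $(\xi,\xi')\mapsto(\xi+\sqrt{-1}\,\mathbf{1},\ \mathbf{1}+\sqrt{-1}\,\xi')$. On the image,
$$
\operatorname{Re}V_1(x)-\operatorname{Re}V_1(x')=V_1(\xi)+V_1(\xi')-2V_1(\mathbf{1}).
$$
So a large ball gives a chain with boundary in $\Omega$. It meets the diagonal once, transversally, at $\xi=\xi'=\mathbf{1}$.

For $V_2$, enlarge $X$ to $X^+$ by allowing $\eta\in\C^{m-1}$, and define $\Omega^+$ accordingly. The group $\mu_m$ of $m$-th roots of unity preserves $V_2$ under the action $\zeta\cdot(\eta,z,w)=(\zeta^{-1}\eta,\zeta z,w)$. It permutes simply transitively the $m$ critical points, which are given by $\eta=0$, $w=0$ and $z_1=\dots=z_m$. These are non-degenerate, because the differences $z_l-z_{l+1}$ are local coordinates on the torus there. In Morse coordinates at one of them, let $D_+$ and $D_-$ be a small real and a small imaginary disk. Then
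$$
\Gamma=\sum_{\zeta,\zeta'\in\mu_m}\zeta^{-1}\zeta'\;(\zeta D_+)\times(\zeta'D_-)
$$
is a cycle of the pair $(X^+\times X^+,\Omega^+)$, with intersection number $\pm m$ with the diagonal. The group $\mu_m\times\mu_m$ acts on it by the character $\chi(\zeta,\zeta')=\zeta/\zeta'$. It suffices to show that $[\Gamma]$ comes from $H_{2N}(X\times X,\Omega)$.

Stratify the complement of $X\times X$ according to which of the coordinates $\eta_l,\eta_l'$ vanish, and remove the strata in order of increasing dimension. By the Gysin sequences, it is enough to show that $\chi$ does not occur in $H_*(Y,Y\cap\Omega^+;\C)$ for any stratum $Y$. Suppose that $\eta_l=0$ on $Y$, the case $\eta'_l=0$ being the same. Let $c\in\C^*$ act on the first factor by
$$
(\eta_i,z_i)\mapsto\begin{cases}(c^{\,l-m}\eta_i,\ c^{\,m-l}z_i)&\text{for }i\le l,\\(c^{\,l}\eta_i,\ c^{-l}z_i)&\text{for }i>l.\end{cases}
$$
This preserves $Y$ and $Y\cap\Omega^+$, and it is trivial on homology because $\C^*$ is connected. A primitive $m$-th root of unity $c$ acts as the element $(c^{-l},1)$ of $\mu_m\times\mu_m$. Since $\chi(c^{-l},1)\ne1$, the character $\chi$ does not occur.
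\end{proof}

\begin{remark}
The diagonal class vanishes if $X$ has a factor $\C^*$ on which $V$ does not depend, because the diagonal of $\C^*$ is a principal divisor. So the obstruction disappears when $L$ is multiplied by the zero section of $T^*S^1$. Non-vanishing of Floer cohomology survives this operation.
\end{remark}

\section{Non-displaceable Lagrangian torus fibers}\label{section_tori}

We now find a leading part of the potential of $L_r(s)$, and then show that under~\eqref{equ_condition} the potential has no critical point over any valued field. On $L_r(s)$, the variables $y$ are related by an invertible monomial substitution to
\begin{equation}\label{equ_units}
T^{-s_j}P_j\quad(2\le j\le n-1),\qquad E_j\quad(1\le j\le n-2).
\end{equation}
We may therefore specify $\gamma$ in Definition~\ref{def_leading} by expressing these as units of $R[[t]]$.

\subsection{Leading parts of the potential}

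Let $0<s<1$ be rational.

\begin{proposition}\label{proposition_r2}
If $r=2$, then $V_2$ is a leading part of $W$, with $\val(c_1)=1+s$.
\end{proposition}

\begin{proof}
For $1\le l\le m-1$ and $j=2l$, consider the Laurent polynomials
\begin{gather*}
z_l=\frac{P_{j+1}}{P_{j-1}},\qquad \eta_l=T^{-s}\frac{P_j}{P_{j+1}},\\
w_l'=T^{-s/2}\,\frac{P_{j+1}E_{j-1}+P_{j-1}E_j}{P_j},\qquad
w_l''=T^{-s/2}\Big(\frac1{E_{j-1}}+\frac1{P_{j-1}P_{j+1}}\Big).
\end{gather*}
Take $z_l,\eta_l\in\C^*$ and $w'_l,w''_l\in\C$ as the coordinates of $X$. Solving these equations gives $P_{j+1}=z_1\cdots z_l$ and $P_j=T^s\eta_lP_{j+1}$, and then elements of $R[[t]]$ of the form
$$
E_{j-1}=-P_{j-1}P_{j+1}+O(t),\qquad E_j=P_{j+1}^2+O(t).
$$
So all the variables~\eqref{equ_units} become units. The terms of~\eqref{equ_W0} with index $j-1$ or $j$ add up as follows:
$$
e_{j-1}+g_{j-1}+f_j+g_j=T^sw_l'w_l'',\qquad f_{j-1}+e_j=T^s\eta_l\Big(z_l+\frac{E_{j+1}}{E_j}\Big).
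$$
We have $E_{j+1}/E_j=-z_{l+1}+O(t)$. For $l=m-1$ this uses $E_{n-1}=P_{n-1}$ and $z_1\cdots z_m=-1$. Hence
$$
W_0=T^s\Big(\sum_l\eta_l(z_l-z_{l+1})+\sum_lw_l'w_l''+O(t)\Big).
$$
A linear change of $w',w''$ turns the second sum into a sum of squares.
\end{proof}

\begin{proposition}\label{proposition_r3}
If $r\ge3$, then $V_1$ is a leading part of $W$, with $\val(c_1)=1+2s$.
\end{proposition}

\begin{proof}
We first extend $W_0$ as in \cite{MR}. Consider sequences $v_j\in\C^2$ with $v_{j+n}=-v_j$, and write $[i,j]=\det(v_i,v_j)$. Those with $v_0=(1,0)$ and $v_1=(0,1)$ form an affine space $\mathbb{A}$ of dimension $2n-4$, with coordinates $[0,j]$ and $[1,j]$ for $2\le j\le n-1$. Put $P_j=[0,j]$ and $E_j=[j,j+1]$. The Pl\"ucker relations give
$$
\frac{[1,j+1]}{P_{j+1}}-\frac{[1,j]}{P_j}=g_j\quad(1\le j\le n-2),\qquad
\frac{[j-1,j+1]}{[j-1,j]}=e_{j-1}+f_j\quad(1\le j\le n-1).
$$
By the first identity, the coordinates of $\mathbb{A}$ are Laurent polynomials in the $P_j$ and $E_j$, and $\sum g_j=[-1,1]/[-1,0]$. Therefore
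\begin{equation}\label{equ_MR}
W_0=\sum_{j\in\Z/n}\frac{[j-1,j+1]}{[j-1,j]}.
\end{equation}

This expression is $\mathrm{GL}_2(\C)$-invariant, and normalizing $v_0,v_1$ is a submersion from the sequences with $[0,1]\ne0$ to $\mathbb{A}$. Let $\theta=\pi/r$, fix $\zeta$ with $\zeta^n=(-1)^{m+1}$, and write
$$
v_j=\zeta^j\exp(\xi_j)\,\big(\cos(j\theta+\psi_j),\ \sin(j\theta+\psi_j)\big)
$$
with small $n$-periodic complex sequences $\xi,\psi$. Let $\mathbf{p}\in\mathbb{A}$ be the image of $\xi=\psi=0$. At $\mathbf{p}$ no $E_j$ vanishes, and $P_j$ vanishes exactly when $r\mid j$. Put $\tau_j=\psi_j-\psi_{j-1}$. The differential of $P_{lr}$ at $\mathbf{p}$ pulls back to a non-zero multiple of
$$
\eta_l\coloneqq\tau_1+\dots+\tau_{lr}.
$$

Next we compute the Hessian. The $j$-th term of~\eqref{equ_MR} is $2\zeta\cos\theta\cdot\exp(\xi_{j+1}-\xi_j+\ell_j)$, where
$$
\ell_j=\log\frac{\sin(2\theta+\tau_j+\tau_{j+1})}{\sin2\theta}-\log\frac{\sin(\theta+\tau_j)}{\sin\theta}.
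$$
Put $\sigma_j=\xi_{j+1}-\xi_j+\ell_j-\frac1n\sum_i\ell_i$. Both $\sigma$ and $\tau$ lie in the space $\mathcal{H}$ of $n$-periodic sequences with sum zero. Together they are local coordinates for $(\xi,\psi)$ modulo additive constants, and such constants do not affect the image in $\mathbb{A}$. Using $(\log\sin)''=-1/\sin^2$, we find that up to terms of third order
\begin{equation}\label{equ_hessian}
W_0=\zeta\cos\theta\,\Big(2n+\langle\sigma,\sigma\rangle+\frac{\langle\tau,\mathcal{D}\tau\rangle}{\sin^22\theta}\Big),\qquad(\mathcal{D}\tau)_j=2\cos2\theta\cdot\tau_j-\tau_{j-1}-\tau_{j+1}.
\end{equation}
Here $\langle\ ,\ \rangle$ is the standard bilinear form, which is non-degenerate on $\mathcal{H}$. The operator $\mathcal{D}$ preserves $\mathcal{H}$. As $r\ge3$, its kernel is two-dimensional, spanned by the sequences $\exp(\pm2\sqrt{-1}j\theta)$. So the quadratic form in~\eqref{equ_hessian} has rank $2n-4$, and $\mathbf{p}$ is a non-degenerate critical point of $W_0$ on $\mathbb{A}$.

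Divide $\Z/n$ into the blocks $(l-1)r<j\le lr$, for $1\le l\le m$. Let $\rho^l$ be the sequence equal to $1-\cos((2j-1)\theta)/\cos\theta$ on the $l$-th block and to zero elsewhere. This expression vanishes for $j\equiv0,1$ modulo $r$. It follows that $\mathcal{D}\rho^l$ equals $2\cos2\theta-2$ on the $l$-th block and zero elsewhere. The entries of $\rho^l$ add up to $r$. We can therefore write $\tau=\frac1r\sum_l(\eta_l-\eta_{l-1})\rho^l+\tau^\circ$, where $\tau^\circ$ has sum zero on every block, and then
$$
\langle\tau,\mathcal{D}\tau\rangle=\frac{2\cos2\theta-2}{r}\sum_{l=1}^m(\eta_l-\eta_{l-1})^2+\langle\tau^\circ,\mathcal{D}\tau^\circ\rangle.
$$

Consequently $\mathbb{A}$ has affine coordinates $(\eta,w)$ centered at $\mathbf{p}$, in which $P_{lr}$ is a non-zero multiple of $\eta_l$ and the quadratic part of $W_0$ is $cV_1$ with $c\ne0$. Substitute $(T^s\eta,T^sw)$ for these coordinates, with $\eta\in(\C^*)^{m-1}$. All the variables~\eqref{equ_units} become units of $R[[t]]$, and $W_0=W_0(\mathbf{p})+cT^{2s}(V_1+O(t))$.
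\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem_segments}]
For rational $0<s<1$, combine Propositions~\ref{proposition_r2}, \ref{proposition_r3} and~\ref{proposition_models} with Theorem~\ref{theorem_criterion}. The other values of $s$ follow because non-displaceability is a closed condition.
\end{proof}

\subsection{Vanishing of Floer cohomology}

Now let $0<s<1$ be real. The logarithmic derivatives of $W_0$ with respect to $y_1^{(j)}$ and $y_2^{(j+1)}$ are
$$
\alpha_j=e_{j-1}+g_j-e_j,\qquad\beta_j=f_j-g_j-f_{j+1}\qquad(1\le j\le n-2).
$$

\begin{lemma}\label{lemma_nocritical}
Assume~\eqref{equ_condition}. Let $P_j,E_j$, for $1\le j\le n-1$, be elements of a field with a non-Archimedean valuation $\val$, such that $\val(P_j)=s_j$ and $\val(E_j)=0$. Then some $\alpha_j$ or $\beta_j$ has valuation at most $2s$.
\end{lemma}

\begin{proof}
Suppose not, and write $\equiv$ for congruence modulo elements of valuation greater than $s$. Since $e_jg_j=f_{j+1}g_{j+1}$, we have
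$$
\alpha_j+\beta_j=(e_{j-1}+f_j)-(e_j+f_{j+1}),\qquad e_j\beta_j+f_{j+1}\alpha_{j+1}=e_jf_j-e_{j+1}f_{j+1}.
$$
All $e_j$ and $f_j$ have valuation at least $-s$. Hence $e_j+f_{j+1}\equiv f_1$ and $e_jf_j\equiv e_1f_1$ for $1\le j\le n-2$. Multiplying the first congruence by $P_{j+1}$ and setting $P_n=0$, we obtain
$$
P_{j+2}\equiv f_1P_{j+1}-e_1f_1P_j\qquad(1\le j\le n-2).
$$
Here $\val(f_1)\ge0$ and $\val(e_1f_1)=0$. After extending the field, choose units $x_1,x_2$ with sum $f_1$ and product $e_1f_1$. By induction $P_j\equiv P_1U_j$ for $1\le j\le n$, where $U_j=\sum_{i=0}^{j-1}x_1^ix_2^{j-1-i}$. Thus $\val(U_j)=s_j$ for $j<n$, and $\val(U_n)>s$.

Since $x_1^r-x_2^r=(x_1-x_2)U_r$, the elements $x_1^r$ and $x_2^r$ have the same residue. So the residue of $U_{lr}/U_r=\sum_ix_1^{ri}x_2^{r(l-1-i)}$ is that of $l\,x_1^{r(l-1)}$. It is non-zero for $l<m$ and zero for $l=m$. Therefore $m$ is the characteristic of the residue field, and in particular a prime.

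Moreover, $r$ is the least positive index for which $U_r$ has residue zero. If $x_1$ and $x_2$ have the same residue, this gives $r=m$. Otherwise $r$ is the multiplicative order of the residue of $x_1/x_2$, which is prime to $m$. Both cases contradict~\eqref{equ_condition}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem_vanishing}]
(1) Differentiating $d^2=W(y)-W(y')$ shows that multiplication by $y_i\,\partial W/\partial y_i$ is null-homotopic. So it suffices to show that these elements generate the unit ideal of the Banach ring $\Lu$. If not, they lie in a maximal ideal, which is closed. The quotient field has a bounded multiplicative norm by \cite[Theorem 1.2.1]{Berkovich}. This norm is non-Archimedean because it is bounded on $\Z$. It agrees with the given norm on the monomials in $T$ and $y$, because the bound applies to them and to their inverses. In this field every $\alpha_j$ and $\beta_j$ vanishes, contrary to Lemma~\ref{lemma_nocritical}.

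(2) We use the canonical model on $H^*(L;\Lambda)$, for $L=L_r(s)$, as in \cite{Fukaya,FOOO}. The torus $L_r(0)$ is monotone, with $\omega=\mu/2$. For small $s$, it is carried to $L$ by a diffeomorphism that is $C^1$-close to the identity. Push the complex structure forward by this diffeomorphism. The result is tamed by $\omega$, gives the same potential $W$, and every non-constant stable disk satisfies $\mu(\beta)\ge2$ and $\omega(\beta)\ge\frac38\mu(\beta)$. We also assume $s<\frac14$.

The contribution of a class $\beta$ to the deformed operation $\mathfrak{m}_k=\mathfrak{m}_k^{\mathfrak{b},b}$ is divisible by $T^{\omega(\beta)}$ and raises degrees by at least $2-k-\mu(\beta)$. Define a new valuation by $\val'(T^a\xi)=a+\frac38\deg\xi$ for homogeneous $\xi\in H^*(L;\C)$. Then $\val'(\mathfrak{m}_2(\xi,\xi'))\ge\val'(\xi)+\val'(\xi')$. The zero class does not contribute to $\mathfrak{m}_1$, since the minimal model of a torus is an exterior algebra. For the basis element $\xi_i\in H^1(L)$ corresponding to $y_i$, the divisor axiom gives
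$$
\mathfrak{m}_1(\xi_i)=\pm\,y_i\frac{\partial W}{\partial y_i}\cdot1+\Big(\text{terms with }\val'\ge\frac32\Big).
$$
Indeed, every other term has $\mu(\beta)\ge4$, or has $\mu(\beta)=2$ and degree at least two. The $y_i$ are units determined by $b$, and the degree two part of $\mathfrak{b}$ only multiplies $E_{n-1}$ by a unit.

By Lemma~\ref{lemma_nocritical}, one of the displayed derivatives has valuation at most $1+2s<\frac32$. So the unit is cohomologous to a cocycle $\xi$ with $\val'(\xi)>0$, and hence to all its $\mathfrak{m}_2$-powers, which tend to zero. The image of $\mathfrak{m}_1$ is a subspace of a finite-dimensional $\Lambda$-vector space, so it is closed. It therefore contains the unit, and the cohomology vanishes.
\end{proof}

\subsection{Other flag manifolds}

\begin{proof}[Proof of Theorem~\ref{theorem_flags}]
Choose $n=rm$ satisfying~\eqref{equ_condition}. The flag manifold fibers over $\Gr(2,n)$, and the fiber is a product of flag manifolds of $\C^2$ and $\C^{n-2}$, possibly points. Let $(\mu_1,\mu_2)$ and $(\mu_3,\dots,\mu_n)$ be their anticanonical weights, each with sum zero, so that $|\mu_i|<n$. Each of their GZ polytopes has a center, at which every facet inequality has slack one and the entry $u_1^{(1)}$ is zero \cite[Section 3]{NNU}. Fix a rational number $0<\epsilon<1/(2n)$, and put
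$$
\lambda=(n,n,0,\dots,0)+\epsilon\mu.
$$

The entries $u_i^{(j)}$ with $i\ge3$ form a GZ pattern for $(\lambda_3,\dots,\lambda_n)$, and $a_{n-1}$ is a pattern for $(\lambda_1,\lambda_2)$. Place both at their centers, so that $u_3^{(3)}=0$ and $a_{n-1}=n$. Let $\hat y$ denote the corresponding variables. Give the remaining entries $a_j,b_j$ their values on $L_r(s)$, with $0<s\le\frac14$. The inequalities~\eqref{equ_facets} are still facets, with $u_3^{(3)}$ in place of $b_1$. The only inequalities in~\eqref{equ_interlace} not yet accounted for are $\lambda_2\ge b_{n-1}$ and $b_j\ge u_3^{(j+1)}$ for $j\ge3$. They have slack greater than $\frac32$. By Theorem~\ref{theorem_NNU},
\begin{equation}\label{equ_flagpotential}
W=T^\epsilon\,\widehat W(\hat y)+T\cdot W_0+\Big(\text{terms with }\val>\frac32\Big).
\end{equation}
Here $\widehat W$ is the sum of the facet monomials of the two small polytopes. The function $W_0$ is given by~\eqref{equ_W0}, now with $P_1=y_3^{(3)}$ and $E_{n-1}=y_1^{(n-1)}P_{n-1}$. As a function of the variables $y$, it involves $\hat y$ only in the terms $f_1$ and $e_{n-2}$, which have non-negative valuation.

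At a critical point of~\eqref{equ_flagpotential} with unit coordinates, all $\alpha_j$ and $\beta_j$ would have valuation greater than $\frac12\ge2s$. So the proof of Theorem~\ref{theorem_vanishing}(1) shows that the universal Floer complex is contractible.

In logarithmic coordinates on the positive orthant, $\widehat W$ is proper and has positive definite Hessian. It therefore has a non-degenerate critical point $\hat y_0$. For $\hat y=\hat y_0$, write $y_3^{(3)}=c'$ and $y_1^{(n-1)}=c'c^n$. Rescaling $y_1^{(j)}$ by $c'c^{j+1}$ and $y_2^{(j)}$ by $c'c^{j-1}$ turns $W_0$ into $c$ times the function $W_0$ of $\Gr(2,n)$. For rational $s$, make the substitution of Proposition~\ref{proposition_r2} or~\ref{proposition_r3}, and let $\nu=\val(c_1)\le\frac32$. In addition, substitute $\hat y=\hat y_0+T^{(\nu-\epsilon)/2}\hat w$. The first term of~\eqref{equ_flagpotential} becomes a constant plus $T^\nu$ times a non-degenerate quadratic form in $\hat w$, up to higher order. The dependence of $T\cdot W_0$ on $\hat w$ has valuation at least $1+(\nu-\epsilon)/2>\nu$. Hence $V_1$ or $V_2$, with more variables $w$, is a leading part of $W$. We conclude as in the proof of Theorem~\ref{theorem_segments}.
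\end{proof}

\section{Displaceable fibers}\label{section_displace}

It remains to prove Theorem~\ref{theorem_displace}. We begin with a necessary condition for non-displaceability that holds in every orbit $\mathcal{O}_\lambda$.

Let $\mathrm{U}(k)^*$ be the dual Poisson Lie group of $\mathrm{U}(k)$, which consists of the upper triangular matrices with positive diagonal. By \cite[Theorems 1.2 and 1.4]{AM}, see also \cite{ALL}, there is a Poisson diffeomorphism $\mathrm{gw}\colon\mathfrak{u}(k)^*\to\mathrm{U}(k)^*$, for a suitable normalization of the bracket, with the following property. For each $l$, the squared singular values of the leading $l\times l$ block of $\mathrm{gw}(x)$ are the exponentials of the eigenvalues of $x^{(l)}$.

\begin{lemma}\label{lemma_triangular}
Suppose that $\Phi_\lambda^{-1}(\bu)$ is non-displaceable. For every $k\le n$ and $c>0$, there is a matrix $Y\in\mathrm{U}(k)^*$ whose leading and trailing $l\times l$ blocks both have squared singular values $\exp(cu_1^{(l)}),\dots,\exp(cu_l^{(l)})$, for all $l\le k$.
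\end{lemma}

\begin{proof}
Let $w_0$ be the antidiagonal permutation matrix and $\iota(Y)=w_0Y^*w_0$. The automorphism $Y\mapsto\iota(Y)^{-1}$ of $\mathrm{GL}_k(\C)$ preserves $\mathrm{U}(k)$ and $\mathrm{U}(k)^*$, and it reverses the sign of the form $\operatorname{Im}\operatorname{tr}$ that defines the Poisson structure. So it is anti-Poisson on $\mathrm{U}(k)^*$. Inversion is also anti-Poisson, and hence $\iota$ is Poisson. It exchanges the singular values of the leading and trailing blocks.

Put $\Theta=\mathrm{gw}^{-1}\circ\iota\circ\mathrm{gw}$ and $\Theta_c(x)=c^{-1}\Theta(cx)$. These are Poisson diffeomorphisms of $\mathfrak{u}(k)^*$ that preserve every orbit, and the family extends smoothly to $c=0$. The linear map $\Theta_0$ is dual to a Lie algebra automorphism and preserves spectra. It is therefore conjugation by an element of $\mathrm{U}(k)$.

The orbits are simply connected. So on each orbit, the vector field $Z_c$ generating the isotopy has a unique Hamiltonian $H_c$ of mean zero. The derivative of $H_c$ along the action of $\xi\in\mathfrak{u}(k)$ is $\pm\langle Z_c,\xi\rangle$. Integrating along paths in $\mathrm{U}(k)$ shows that $H_c(x)-H_c(gxg^{-1})$ is smooth in $(c,g,x)$. Averaging over $g$ shows that $H_c(x)$ is smooth in $(c,x)$.

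The map $x\mapsto x^{(k)}$ is Poisson. Composing conjugation with the flow of $H_c(x^{(k)})$, we obtain a Hamiltonian diffeomorphism $\varphi_c$ of $\mathcal{O}_\lambda$ with $\varphi_c(x)^{(k)}=\Theta_c(x^{(k)})$. By hypothesis, some $x$ in the fiber has $\varphi_c(x)$ in the fiber. Take $Y=\mathrm{gw}(cx^{(k)})$, so that $\iota(Y)=\mathrm{gw}(c\,\varphi_c(x)^{(k)})$.
\end{proof}

\begin{lemma}\label{lemma_tropical}
Suppose that the fiber of $\Gr(2,n)$ over $\bu$ is non-displaceable. Then $\bu$ has the form~\eqref{equ_depth}, and for $i,l\ge1$ with $i+l+1\le n$, the minimum of
\begin{equation}\label{equ_tropical}
s_l+s_i,\qquad s_{l+1}+s_{i+1},\qquad s_{l+i+1}
\end{equation}
is attained at least twice.
\end{lemma}

\begin{proof}
The diagonal entries of $x$ are constant on the fiber. If two of them differ, a permutation matrix displaces the fiber, as observed in \cite{Pabiniak}. So they all equal $2$, which gives $a_j+b_j=2j$ and hence~\eqref{equ_depth}.

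Let $k=i+l+1$ and take $Y$ from Lemma~\ref{lemma_triangular}. The matrix $Y^*Y-1$ is positive semidefinite of rank at most two. Write it as $Q^*Q$, where $Q$ is a $2\times k$ matrix. Let $Q_j$ consist of the first $j$ columns of $Q$ and $Q'_j$ of the others. Put $G_j=1+Q_jQ_j^*$, with $G_0=1$.

The leading $j\times j$ block of $Y^*Y$ is $1+Q_j^*Q_j$, so $G_j$ has eigenvalues $\exp(ca_j)$ and $\exp(cb_j)$. The Schur complement of that block is $1+Q_j'^*G_j^{-1}Q_j'$. It also equals $Y'^*Y'$, where $Y'$ is the trailing block of $Y$ of size $k-j$. Hence $G_j^{-1}G_k=1+G_j^{-1}Q'_jQ_j'^*$ has eigenvalues $\exp(ca_{k-j})$ and $\exp(cb_{k-j})$. Finally $G_{j+1}-G_j$ has rank at most one, so $G_j^{-1}G_{j+1}$ has eigenvalues $\exp(2c)$ and $1$.

Positive definite $2\times2$ matrices modulo scalars form hyperbolic $3$-space. In a suitable normalization, the distance $\rho(G,G')$ is half the logarithm of the ratio of the eigenvalues of $G^{-1}G'$. Thus
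$$
\rho(G_0,G_j)=c(1-s_j),\qquad\rho(G_j,G_k)=c(1-s_{k-j}),\qquad\rho(G_j,G_{j+1})=c.
$$
The three ways of pairing the points $G_0,G_l,G_{l+1},G_k$ give three sums of distances. They are $2c$ minus $c$ times the numbers~\eqref{equ_tropical}. By Gromov's four-point condition, the two largest sums differ by at most a universal constant. Divide by $c$ and let $c\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem_displace}]
Recall that $s_1=0$, $s_n=1$ and $s_j\le1$. Lemma~\ref{lemma_tropical} with $i=1$ says that the minimum of $s_l$, $s_{l+1}+s_2$ and $s_{l+2}$ is attained twice. If $s_2<0$, induction gives $s_j=(j-1)s_2$, contradicting $s_n=1$. So $s_2\ge0$, and then $s_j\ge0$ for all $j$ by induction. If $s_{l+1}$ and $s_{l+2}$ are positive, so is $s_l$. Since $s_1=0$, no two consecutive $s_j$ are positive.

Fix $0<\tau\le1$, and let $r=r(\tau)\ge2$ be the least index with $s_r\ge\tau$. Then $s_{r-1}=0$. By Lemma~\ref{lemma_tropical} with $i=r-1$, the minimum of $s_l$, $s_{l+1}+s_r$ and $s_{l+r}$ is attained twice for $1\le l\le n-r$. The middle number is at least $\tau$, so $s_l\ge\tau$ if and only if $s_{l+r}\ge\tau$. Therefore $\{j\mid s_j\ge\tau\}$ is the set of multiples of $r$ in $\{1,\dots,n\}$. It contains $n$, so $r$ divides $n$. These sets are nested as $\tau$ varies, so the numbers $r(\tau)$, together with $n$, form a chain under divisibility. Since $\bu=\int_0^1\bu_{r(\tau)}\,d\tau$, the theorem follows.
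\end{proof}

\end{document}
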